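\documentclass[11pt, reqno]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amssymb, amsmath, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\lin}[1]{\langle #1\rangle}

\title{On partial unimodality for face numbers of convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

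\begin{document}

\begin{abstract}
We prove Bj\"orner's partial unimodality conjecture: the face numbers of every convex polytope increase strictly along the first quarter of the dimensions and decrease strictly along the last quarter. This follows from an optimal lower bound for the number of $(k+1)$-faces containing a member of a given family of $k$-faces, which we derive from the decomposition theorem and the hard Lefschetz theorem for the intersection cohomology of fans. The same bound determines the extreme ratios of any two face numbers. It also gives Kalai's generalized upper bound conjecture for arbitrary $d$-polytopes, up to an additive error $\lceil d/2\rceil$ in the number of vertices.
\end{abstract}

\maketitle

{\bf Mathematics Subject Classification (2020)} 52B05, 14M25, 32S60, 05E45.

\vspace{0.3cm}

{\bf Keywords:} Convex Polytopes, Face Numbers, Intersection Cohomology, Decomposition Theorem, Hard Lefschetz Theorem.

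\section{Introduction}

This article is concerned with the shape of the \emph{$f$-vector} $(f_{0},\ldots,f_{d-1})$ of a convex polytope $P$ of dimension $d$, where $f_{k}=f_{k}(P)$ is the number of $k$-dimensional faces. For simplicial polytopes, and dually for simple ones, the $f$-vectors are classified by the $g$-theorem \cite{BL81, Sta80}. They need not be unimodal \cite{Bjo81, BL81}, but Bj\"orner \cite{Bjo94} showed that in the simplicial case they increase along the first half and decrease along the last quarter. For arbitrary polytopes of dimension $d\geq 3$ he conjectured that
\begin{equation}\label{eq-bjorner}
f_{0}<f_{1}<\cdots<f_{\lceil (d-1)/4\rceil}\quad\text{and}\quad f_{\lfloor 3(d-1)/4\rfloor}>\cdots>f_{d-2}>f_{d-1}.
\end{equation}
This is the \emph{partial unimodality conjecture}, see \cite{Bjo94}, \cite[Lecture 2]{Zie07}.

Intersection cohomology extends part of the $g$-theorem to all polytopes \cite{Sta87, BBFK02, BL03, Kar04}. However, the resulting Betti numbers depend on the numbers of chains of faces, and the face numbers cannot be recovered from them. In small dimension one can still extract information on the $f$-vector from inequalities between chain counts \cite{Wer05}. In arbitrary dimension, the strongest result toward (\ref{eq-bjorner}) that we know is due to Hinman \cite{Hin23}. Put
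$$w_{k}=w_{k}(d):=\frac{1}{2}\left[\binom{\lceil d/2\rceil}{k}+\binom{\lfloor d/2\rfloor}{k}\right].$$
Using solid angles, he proved that $f_{k}\geq w_{k}f_{0}$ and $f_{d-1-k}\geq w_{k}f_{d-1}$. In particular $f_{k}\geq\min(f_{0},f_{d-1})$, which answered a question of B\'ar\'any. These bounds compare a face number with the two ends of the $f$-vector, while (\ref{eq-bjorner}) asks for a comparison between neighbouring entries.

Our first result settles the conjecture.

\begin{thmA}[See Theorem \ref{theo-bjorner}]
The inequalities $(\ref{eq-bjorner})$ hold for every convex polytope of dimension $d\geq 3$. For each such $d$, neither of the two chains can be made longer.
\end{thmA}

Theorem A comes from an inequality for arbitrary families of faces. If $\cF$ is a set of $k$-faces of $P$, then its \emph{upper shadow} $\nabla\cF$ is the set of $(k+1)$-faces containing a member of $\cF$.

\begin{thmB}[See Theorem \ref{theo-shadow} and Corollary \ref{cor-ratio}]
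Let $P$ be a convex polytope of dimension $d\geq 2$, let $0\leq k<\lceil d/2\rceil$, and let $\cF$ be a non-empty set of $k$-faces of $P$. Then
$$|\nabla\cF|\geq\frac{w_{k+1}}{w_{k}}\,|\cF|,$$
with strict inequality if $k\geq 1$. In particular,
$$\frac{f_{0}}{w_{0}}\leq\frac{f_{1}}{w_{1}}<\frac{f_{2}}{w_{2}}<\cdots<\frac{f_{\lceil d/2\rceil}}{w_{\lceil d/2\rceil}}.$$
The constants are optimal, even when $\cF$ is the set of all $k$-faces.
\end{thmB}

Hinman's theorem is the statement that the first term of the last chain is the smallest one.

Next we compare with the cyclic polytope $C(n,d)$ on $n$ vertices. Let $K$ be a subcomplex of the boundary complex of a $d$-polytope and let $j\leq i$. Kalai's \emph{generalized upper bound conjecture} predicts that $f_{i}(K)\geq f_{i}(C(n,d))$ implies $f_{j}(K)\geq f_{j}(C(n,d))$. Kalai \cite{Kal91} treated simplicial polytopes by algebraic shifting. For $i<\lfloor d/2\rfloor$ the statement follows from Wegner's extension of the Kruskal--Katona theorem \cite{Weg84}. We do not obtain the conjecture in its exact form, but we prove it for all polytopes up to a shift that does not depend on $n$.

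\begin{thmC}[See Theorem \ref{theo-kalai}]
Let $K$ be a subcomplex of the boundary complex of a convex polytope of dimension $d\geq 2$. Let $0\leq j\leq i\leq d-1$ and $n>d$. If $f_{i}(K)\geq f_{i}(C(n+\lceil d/2\rceil,d))$, then $f_{j}(K)\geq f_{j}(C(n,d))$.
\end{thmC}

For a simple polytope and the family of all its $k$-faces, Theorem B can be read off from the formula $f_{k}=\sum_{j}\binom{j}{k}h_{j}$, because the $h$-vector is nonnegative and symmetric. The core of the article is the following substitute for this formula.

\begin{thmD}[See Theorem \ref{theo-eta}]
Let $P$ be a convex $d$-polytope, let $0\leq k\leq d-2$, and let $\cF$ be a non-empty set of $k$-faces of $P$. There exist real numbers $\eta_{0},\ldots,\eta_{d}\geq 0$, with $\eta_{d}>0$ and $\eta_{j}\leq\eta_{d-j}$ for $j\leq d/2$, such that
$$|\cF|=\sum_{j=0}^{d}\binom{j}{k}\eta_{j}\quad\text{and}\quad|\nabla\cF|\geq\sum_{j=0}^{d}\binom{j}{k+1}\eta_{j}.$$
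\end{thmD}

The proof has three steps.
\begin{itemize}
\item[(1)] By the decomposition theorem, equivariant intersection cohomology classes are piecewise polynomial functions on a triangulation of the normal fan. Brion's integration formula \cite{Bri97} turns such a function into a rational function on each cone. We evaluate it at one general point for each member of $\cF$, and obtain a graded module $Q$.
\item[(2)] One graded piece of $Q$ has dimension $|\cF|$. A residue computation on a plane shows that the dimensions of the preceding pieces add up to at most $|\nabla\cF|$.
\item[(3)] The module $Q$ inherits the surjectivity part of the hard Lefschetz theorem, for an open set of Lefschetz directions. Varying the direction gives the inequalities $\eta_{j}\leq\eta_{d-j}$.
\end{itemize}
Several ingredients have precedents. For simplicial complexes, evaluation at a general point appears in Lee's theory of stresses \cite{Lee96}. Passing hard Lefschetz from intersection cohomology to a smaller space that counts strata is the method of Bj\"orner--Ekedahl \cite{BE09} and Huh--Wang \cite{HW17}. Step (3) plays the role of the shifting argument of \cite{Kal91}. We replace generic initial ideals by a first-order perturbation, a device that is also used in \cite{Adi18}.

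The article is organized as follows. Section \ref{sec-two} recalls what we need on intersection cohomology of fans and proves two lemmas of linear algebra. Steps (1) and (2) occupy Section \ref{sec-three}, and Step (3) is carried out in Section \ref{sec-four}. Theorems D and B are proved in Section \ref{sec-five}. In Section \ref{sec-six} we deduce Theorems A and C, together with applications to antichains of faces and to regular subdivisions.

\medskip

\emph{Perspective.} For subcomplexes of simplicial polytopes, the exact comparison with $C(n,d)$ uses the multiplication of the face ring. The module $Q$ comes with no multiplication, and we do not know how to remove the shift in Theorem C. We also do not know whether Theorem B holds for non-polytopal spheres.

\subsection{Convention}
Vector spaces are real. \emph{Cones} are strictly convex and polyhedral, and no rationality is assumed. Linear forms have degree $1$, so our degrees are half of the cohomological ones. All graded modules have finite-dimensional pieces and vanish in negative degrees.

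\section{Preliminaries}\label{sec-two}
We fix notation and state the known results on which the proofs rely.

\subsection{Polytopes and fans}\label{sec-fans}
We refer to \cite{Zie95} for convex polytopes. Let $V$ be a finite-dimensional vector space. For a cone $\tau\subset V$ we write $\lin{\tau}$ for its linear span. For a fan $\Delta$ in $V$, we denote by $\cA(\Delta)$ the graded ring of functions on the support of $\Delta$ that are polynomial on each cone. It is an algebra over the ring $\R[V]$ of polynomial functions on $V$. Declaring the subfans of $\Delta$ to be the open subsets, we obtain a sheaf of rings $\cA_{\Delta}$ on $\Delta$.

To a polytope $P\subset\R^{d}$ of dimension $d$ we attach the cone $\sigma_{P}$ of affine functions that are nonnegative on $P$. It is full-dimensional in the space $V\simeq\R^{d+1}$ of all affine functions. Sending a face of $P$ to the set of elements of $\sigma_{P}$ vanishing on it gives an inclusion-reversing bijection between the faces of $P$ and those of $\sigma_{P}$. The $k$-faces of $P$ correspond to the faces of dimension $d-k$.

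\subsection{Intersection cohomology of fans}
Every fan $\Delta$ carries a sheaf $\cL_{\Delta}$ of graded $\cA_{\Delta}$-modules, called the \emph{minimal extension sheaf}. Up to isomorphism it depends only on the ringed space $(\Delta,\cA_{\Delta})$, and its restriction to a subfan is the minimal extension sheaf of that subfan. For a rational fan, its sections compute the equivariant intersection cohomology of the associated toric variety. When the support of $\Delta$ is a cone, $\cL(\Delta,\partial\Delta)$ stands for the module of sections vanishing on the relative boundary. The next statement collects the properties that we use; see also the survey \cite{Bra06}.

\begin{theorem}\cite{BBFK02, BL03}\label{theo-IH}
Let $\Delta$ be a fan in $V$.
\begin{itemize}
\item[(1)] The sheaf $\cL_{\Delta}$ is flabby, and its stalk at the zero cone is $\R$ in degree $0$. If $\Delta$ is simplicial, then $\cL_{\Delta}=\cA_{\Delta}$.
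\item[(2)] \emph{(Decomposition theorem.)} If $\pi:\widetilde{\Delta}\rightarrow\Delta$ is a simplicial subdivision, then $\cL_{\Delta}$ is a direct summand of the graded $\cA_{\Delta}$-module $\pi_{\star}\cA_{\widetilde{\Delta}}$.
\item[(3)] \emph{(Poincar\'e duality in top degree.)} If the support of $\Delta$ is a cone of dimension $r$, then the degree $r$ part of $\cL(\Delta,\partial\Delta)/V^{\star}\cL(\Delta,\partial\Delta)$ is one-dimensional.
\end{itemize}
\end{theorem}

The following is the \emph{hard Lefschetz theorem}, due to Karu in this generality.

\begin{theorem}\cite{Kar04}\label{theo-HL}
Let $\Delta$ be a complete fan in a vector space $W$ of dimension $d$, and let $\ell\in\cA(\Delta)$ be a strictly convex conewise linear function. Set $IH=\cL(\Delta)/W^{\star}\cL(\Delta)$. Then $\ell^{d-2i}:IH_{i}\rightarrow IH_{d-i}$ is an isomorphism for $0\leq i\leq d/2$.
\end{theorem}

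We use it in a form where the center of projection is allowed to move.

\begin{corollary}\label{cor-HL}
Let $\sigma$ be a full-dimensional cone in a vector space $V$ of dimension $d+1$. Let $\Sigma$ be the fan of its proper faces and set $L=\cL(\Sigma)$. If $e$ is an interior point of $\sigma$ and $\ell\in V^{\star}$ satisfies $\ell(e)=1$, then
$$L_{d-i}=\ell^{d-2i}L_{i}+e^{\perp}L_{d-i-1}\quad\text{for }0\leq i\leq d/2,$$
where $e^{\perp}\subset V^{\star}$ is the space of linear forms vanishing at $e$.
\end{corollary}
\begin{proof}
The projection $V\rightarrow W=V/\R e$ identifies $\Sigma$, as a ringed space, with a complete fan in $W$, and $W^{\star}=e^{\perp}$. In the coordinates $V\simeq W\times\R$ given by $\ell$, the boundary of $\sigma$ is the graph of a convex function whose domains of linearity are the images of the facets of $\sigma$. So $\ell$ becomes a strictly convex conewise linear function, and Theorem \ref{theo-HL} applies.
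\end{proof}

\subsection{Two lemmas of linear algebra}\label{sec-linalg}
Fix $N\geq 1$. Let $S_{n}$ be the space of homogeneous polynomials of degree $n$ in the variables $Y_{1},\ldots,Y_{N}$, and set
$$s_{n}:=\dim S_{n}=\binom{n+N-1}{N-1}.$$
Let $X$ be a finite-dimensional vector space. For a subspace $Z\subset S_{n}\otimes X$ we put
$$Z^{+}:=\sum_{a=1}^{N}Y_{a}Z\subset S_{n+1}\otimes X\quad\text{and}\quad Z^{-}:=\sum_{a=1}^{N}\partial_{a}Z\subset S_{n-1}\otimes X,$$
where $\partial_{a}$ is the derivative with respect to $Y_{a}$. The first lemma is a linear version of the classical normalized matching property of monomials.

\begin{lemma}\label{lem-LYM}
We have $\dim Z^{+}/s_{n+1}\geq\dim Z/s_{n}$. If $n\geq 1$, then also $\dim Z^{-}/s_{n-1}\geq\dim Z/s_{n}$.
\end{lemma}
\begin{proof}
Choose a basis $(x_{b})$ of $X$. Order the monomials $Y^{\alpha}\otimes x_{b}$ first by $b$ and then lexicographically by $\alpha$. Let $B$, $B^{+}$, $B^{-}$ be the sets of leading monomials of the nonzero elements of $Z$, $Z^{+}$, $Z^{-}$. Their cardinalities are the dimensions of these spaces. If $f$ has leading monomial $m=Y^{\alpha}\otimes x_{b}$, then $Y_{a}f$ has leading monomial $Y_{a}m$. If moreover $\alpha_{a}>0$, then $\partial_{a}f$ has leading monomial $m/Y_{a}$.

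Whenever $\alpha_{a}>0$, join $m$ to $m/Y_{a}$ by an edge of weight $\alpha_{a}$. At a monomial of degree $n$, the edges going down have total weight $n$ and the edges going up have total weight $n+N$. All neighbours of elements of $B$ lie in $B^{+}\cup B^{-}$. Summing the weights, we get
$$(n+N)|B|\leq(n+1)|B^{+}|\quad\text{and}\quad n|B|\leq(n+N-1)|B^{-}|.$$
Since $s_{n+1}/s_{n}=(n+N)/(n+1)$, these are the required inequalities.
\end{proof}

\begin{lemma}\label{lem-rank}
Let $\Phi_{\varepsilon}:E\rightarrow E'$ be linear maps between finite-dimensional vector spaces, depending polynomially on $\varepsilon\in\R$, and let $\Phi_{0}'$ be the derivative at $\varepsilon=0$. If the rank of $\Phi_{\varepsilon}$ is constant near $0$, then $\Phi_{0}'(\ker\Phi_{0})\subset{\rm im}\,\Phi_{0}$.
\end{lemma}
\begin{proof}
Choose $v_{1},\ldots,v_{p}\in E$ whose images form a basis of ${\rm im}\,\Phi_{0}$, and let $v\in\ker\Phi_{0}$. The vector $\Phi_{\varepsilon}(v)/\varepsilon$ tends to $\Phi_{0}'(v)$ as $\varepsilon\rightarrow 0$. If this limit were outside ${\rm im}\,\Phi_{0}$, then $\Phi_{\varepsilon}(v_{1}),\ldots,\Phi_{\varepsilon}(v_{p}),\Phi_{\varepsilon}(v)$ would be linearly independent for small $\varepsilon\neq 0$, against the assumption.
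\end{proof}

\section{Intersection cohomology and families of faces}\label{sec-three}
In this section we attach a graded module to a family of faces of a cone. Throughout, $\sigma$ is a full-dimensional cone in a vector space $V$ of dimension $d+1$, and $\Sigma$ is the fan of its proper faces. We fix a simplicial subdivision $\pi:\widetilde{\Sigma}\rightarrow\Sigma$ and realize $\cL=\cL_{\Sigma}$ as a direct summand of $\pi_{\star}\cA_{\widetilde{\Sigma}}$. Thus
$$L:=\cL(\Sigma)\subset\cA(\widetilde{\Sigma})$$
is a graded $\R[V]$-submodule. Since $\cL$ is flabby, $L_{0}$ is nonzero, so it consists of the constant functions.

\subsection{Integration along a face}
Choose a volume form $\omega_{\tau}$ on $\lin{\tau}$ for each $\tau\in\Sigma$. Let $\tau\in\Sigma$ be of dimension $r$, and let $\delta\in\widetilde{\Sigma}$ be an $r$-dimensional cone contained in $\tau$. Take generators $v_{1},\ldots,v_{r}$ of $\delta$ and let $x_{1},\ldots,x_{r}$ be the dual coordinates on $\lin{\tau}$. The rational function
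$$\varphi_{\delta}:=\frac{1}{|\omega_{\tau}(v_{1},\ldots,v_{r})|\,x_{1}\cdots x_{r}}$$
does not depend on the choice of the generators.

\begin{definition}(cf.\ \cite{Bri97})
For $u\in\cA(\widetilde{\Sigma})$, the \emph{integral of $u$ along $\tau$} is the rational function
$$I_{\tau}(u):=\sum_{\delta}u_{\delta}\,\varphi_{\delta}$$
on $\lin{\tau}$. Here $\delta$ runs over the $r$-dimensional cones of $\widetilde{\Sigma}$ contained in $\tau$, and $u_{\delta}$ is the polynomial on $\lin{\tau}$ that agrees with $u$ on $\delta$. For $\tau=\{0\}$ we set $I_{\tau}(u)=u(0)$.
\end{definition}

The map $I_{\tau}$ is $\R[V]$-linear, lowers degrees by $r$, and depends only on the restriction of $u$ to $\tau$. For each facet $\gamma$ of $\tau$ we choose a nonzero linear form $\lambda_{\gamma}=\lambda_{\tau,\gamma}$ on $\lin{\tau}$ that vanishes on $\gamma$ and is nonnegative on $\tau$. The next lemma says that the walls created by the subdivision contribute no poles.

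\begin{lemma}\label{lem-residue}
Let $\tau\in\Sigma$ be a nonzero cone and let $u\in\cA(\widetilde{\Sigma})$.
\begin{itemize}
\item[(1)] The function $I_{\tau}(u)\cdot\prod_{\gamma}\lambda_{\gamma}$ is a polynomial, where $\gamma$ runs over the facets of $\tau$.
\item[(2)] For each facet $\gamma$, the restriction of $\lambda_{\gamma}I_{\tau}(u)$ to $\lin{\gamma}$ is a positive multiple of $I_{\gamma}(u)$.
\end{itemize}
In particular, $I_{\tau}(1)\neq 0$.
\end{lemma}
\begin{proof}
Let $H\subset\lin{\tau}$ be the kernel of a nonzero linear form $\lambda$. Equip $H$ with the volume form $\omega_{H}$ such that $\omega_{\tau}=\lambda\wedge\omega_{H}$. The function $\varphi_{\delta}$ has at most a simple pole along $H$, and it has a pole exactly when some facet $\delta'$ of $\delta$ lies in $H$. In that case, number the generators so that $\delta'$ is spanned by $v_{1},\ldots,v_{r-1}$. Then $\lambda=\lambda(v_{r})x_{r}$ and
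$$|\omega_{\tau}(v_{1},\ldots,v_{r})|=|\lambda(v_{r})|\cdot|\omega_{H}(v_{1},\ldots,v_{r-1})|.$$
Therefore
$$(\lambda\,u_{\delta}\,\varphi_{\delta})_{|H}={\rm sign}(\lambda(v_{r}))\,u_{\delta'}\,\varphi_{\delta'},$$
where $\varphi_{\delta'}$ is computed with $\omega_{H}$.

Suppose that $H$ is not the span of a facet of $\tau$. Then every such $\delta'$ meets the relative interior of $\tau$, and is a facet of exactly two cones $\delta$, one on each side of $H$. Their contributions cancel, so $I_{\tau}(u)$ has no pole along $H$. This gives (1). If $\lambda=\lambda_{\gamma}$, then the cones $\delta'$ are the maximal cones of the subdivision of $\gamma$, and each occurs once, with positive sign. This gives (2). The last claim follows from (2) by induction on the dimension of $\tau$.
\end{proof}

We now show that intersection cohomology separates the faces of a given dimension.

\begin{lemma}\label{lem-separate}
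Let $\tau\in\Sigma$ be of dimension $r\geq 1$. There exists $u\in L_{r}$ such that $I_{\tau}(u)=1$ and $I_{\tau'}(u)=0$ for every other $r$-dimensional cone $\tau'\in\Sigma$.
\end{lemma}
\begin{proof}
Let $M$ be the module of functions on $\tau$ that are polynomial on each cone of $\widetilde{\Sigma}$ contained in $\tau$ and vanish on the relative boundary of $\tau$. By Lemma \ref{lem-residue}, $I_{\tau}$ sends $M$ to polynomials. Hence it kills $M_{r-1}$ and induces a linear form on $M_{r}/V^{\star}M_{r-1}$. This form is nonzero. Indeed, consider the function equal to $x_{1}\cdots x_{r}$ on one maximal cone $\delta$ and to $0$ on the others. It belongs to $M_{r}$, and its integral is a nonzero constant.

Let $M'$ be the module of sections of $\cL$ over the fan of faces of $\tau$ that vanish on the boundary. It is a direct summand of $M$, so the map
$$M'_{r}/V^{\star}M'_{r-1}\rightarrow M_{r}/V^{\star}M_{r-1}$$
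is injective. Both spaces are one-dimensional by Theorem \ref{theo-IH} (3), applied to the fan of faces of $\tau$ and to its subdivision. So there is $u\in M'_{r}$ with $I_{\tau}(u)=1$. Extending $u$ by zero, we get a section of $\cL$ over the subfan of all cones of dimension at most $r$. As $\cL$ is flabby, this section extends to an element of $L_{r}$, which has the required properties.
\end{proof}

\subsection{The evaluation module}\label{sec-eval}
Fix an integer $r$ with $2\leq r\leq d$, and a non-empty set $\cF$ of $r$-dimensional cones of $\Sigma$. We write $\partial\cF$ for the set of facets of members of $\cF$. Choose linear subspaces $U\subset U'\subset V$, of codimensions $r-1$ and $r-2$, satisfying the following conditions.
\begin{itemize}
\item[(G1)] The subspace $U$ meets the interior of $\sigma$.
\item[(G2)] For each $\tau\in\cF$, the intersection $U\cap\lin{\tau}$ is a line $\R p_{\tau}$. Moreover, $\lambda_{\gamma}(p_{\tau})\neq 0$ for every facet $\gamma$ of $\tau$, and $I_{\tau}(1)(p_{\tau})\neq 0$.
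\item[(G3)] For each $\tau\in\cF$ and any two distinct facets $\gamma,\gamma'$ of $\tau$, we have $U'\cap\lin{\gamma}\cap\lin{\gamma'}=0$.
\end{itemize}
Such a choice is possible. Indeed, $I_{\tau}(1)\neq 0$ by Lemma \ref{lem-residue}, and $\lin{\gamma}\cap\lin{\gamma'}$ has dimension $r-2$. So (G2) and (G3) are finitely many non-empty Zariski open conditions on the variety of flags $U\subset U'$, and they hold on a subset that is dense for the Euclidean topology. Condition (G1) defines a non-empty Euclidean open subset.

By (G2) and Lemma \ref{lem-residue}, every function $I_{\tau}(u)$ is regular at $p_{\tau}$.

\begin{definition}
For $t\geq 0$, let $Q_{t}$ be the image of the linear map
$$L_{t}\rightarrow\R^{\cF},\quad u\mapsto\big(I_{\tau}(u)(p_{\tau})\big)_{\tau\in\cF}.$$
The \emph{evaluation module} of $\cF$ is the graded vector space $Q:=\bigoplus_{t\geq 0}Q_{t}$.
\end{definition}

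Since $I_{\tau}$ is $\R[V]$-linear, $Q$ is a quotient module of $L$. A homogeneous polynomial $f$ acts by multiplying the coordinate indexed by $\tau$ by $f(p_{\tau})$. All the points $p_{\tau}$ lie in $U$, so $Q$ is a graded module over $\R[U]$.

\begin{proposition}\label{prop-count}
We have
$$|\cF|=\dim Q_{r}\quad\text{and}\quad|\partial\cF|\geq\sum_{t=0}^{r-1}\dim Q_{t}.$$
\end{proposition}
\begin{proof}
The equality follows from Lemma \ref{lem-separate}.

For $\gamma\in\partial\cF$ we have $U\cap\lin{\gamma}=0$ by (G2), so $U'\cap\lin{\gamma}$ is a line $\R p_{\gamma}$. If $\gamma$ is a facet of $\tau\in\cF$, then each facet of $\gamma$ lies in a second facet of $\tau$. Hence, by (G3) and Lemma \ref{lem-residue}, every function $I_{\gamma}(u)$ is regular at $p_{\gamma}$.

Pick $z\in V^{\star}$ with $U=U'\cap\ker z$. For $0\leq t\leq r-1$, choose a subspace $B_{t}\subset L_{t}$ that maps isomorphically onto $Q_{t}$. It suffices to prove that the linear map
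$$\bigoplus_{t=0}^{r-1}B_{t}\rightarrow\R^{\partial\cF},\quad(u_{0},\ldots,u_{r-1})\mapsto\big(I_{\gamma}(u)(p_{\gamma})\big)_{\gamma\in\partial\cF},\quad\text{where }u=\sum_{t=0}^{r-1}z^{r-1-t}u_{t},$$
is injective. Assume that $(u_{0},\ldots,u_{r-1})$ is a nonzero element of the kernel, and let $t_{0}$ be the largest index with $u_{t_{0}}\neq 0$.

Fix $\tau\in\cF$ and let $m$ be its number of facets. As $u$ has degree $r-1$, Lemma \ref{lem-residue} (1) gives
$$I_{\tau}(u)=\frac{g}{\prod_{\gamma}\lambda_{\gamma}},$$
where $g$ is a homogeneous polynomial of degree $m-1$ on $\lin{\tau}$. By Lemma \ref{lem-residue} (2), the number $g(p_{\gamma})$ is a multiple of $I_{\gamma}(u)(p_{\gamma})$, so it is zero for each facet $\gamma$ of $\tau$. Now $\Pi:=U'\cap\lin{\tau}$ is a plane by (G2), and the $m$ lines $\R p_{\gamma}\subset\Pi$ are distinct by (G3). A binary form of degree $m-1$ vanishing on $m$ distinct lines is zero. Thus $g_{|\Pi}=0$. No form $\lambda_{\gamma}$ vanishes identically on $\Pi$, since $p_{\tau}\in\Pi$. We obtain the identity
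$$\sum_{t=0}^{t_{0}}z^{r-1-t}\,I_{\tau}(u_{t})=0$$
of rational functions on $\Pi$. The linear form $z_{|\Pi}$ is nonzero and vanishes at $p_{\tau}$, whereas all the $I_{\tau}(u_{t})$ are regular at $p_{\tau}$. Dividing by $z^{r-1-t_{0}}$ and evaluating at $p_{\tau}$, we find $I_{\tau}(u_{t_{0}})(p_{\tau})=0$.

This holds for every $\tau\in\cF$. So $u_{t_{0}}$ maps to zero in $Q_{t_{0}}$, which contradicts the choice of $B_{t_{0}}$.
\end{proof}

\begin{example}
Let $\tau=\{|x_{1}|\leq x_{3},\,|x_{2}|\leq x_{3}\}\subset\R^{3}$ be the cone over a square, subdivided along the plane $x_{1}=x_{2}$. Up to a positive factor, $I_{\tau}(1)$ is equal to
$$\frac{1}{(x_{3}-x_{1})(x_{3}+x_{2})(x_{1}-x_{2})}+\frac{1}{(x_{3}-x_{2})(x_{3}+x_{1})(x_{2}-x_{1})}=\frac{2x_{3}}{(x_{3}^{2}-x_{1}^{2})(x_{3}^{2}-x_{2}^{2})}.$$
There is no pole along the diagonal. This is why Proposition \ref{prop-count} involves only faces of $\sigma$, and no other cones of the subdivision.
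\end{example}

\section{Lefschetz quotients}\label{sec-four}
This section is purely algebraic. Its aim is Proposition \ref{prop-beta}, which describes the Hilbert function of a module such as $Q$. We fix an integer $d$ and a vector space $U$ of dimension $N+1\geq 2$. For a nonzero vector $e\in U$, we denote by $\fa_{e}\subset U^{\star}$ the space of linear forms vanishing at $e$, and by $\fa_{e}^{n}\subset\R[U]$ the span of the products of $n$ such forms.

\begin{definition}\label{def-lef}
A graded $\R[U]$-module $Q$ is a \emph{Lefschetz quotient of weight $d$} on a non-empty open subset $\Omega\subset U\setminus\{0\}$ if
$$Q_{d-i}=\ell^{d-2i}Q_{i}+\fa_{e}Q_{d-i-1}$$
for all $e\in\Omega$, all $\ell\in U^{\star}$ with $\ell(e)=1$, and all $0\leq i\leq d/2$.
\end{definition}

\subsection{The filtration attached to a direction}
Let $Q$ be a graded $\R[U]$-module, let $e\in U$ be nonzero, and write $\fa=\fa_{e}$. For $i,n\geq 0$ we set
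$$G_{i,n}:=\fa^{n}Q_{i}/\fa^{n+1}Q_{i-1}\quad\text{and}\quad\beta_{i,n}:=\frac{\dim G_{i,n}}{s_{n}},$$
with $s_{n}$ as in Subsection \ref{sec-linalg}. The spaces $G_{i,t-i}$ are the successive quotients of the filtration $\fa^{t}Q_{0}\subset\fa^{t-1}Q_{1}\subset\cdots\subset Q_{t}$. Hence
\begin{equation}\label{eq-hilb}
\dim Q_{t}=\sum_{i=0}^{t}\beta_{i,t-i}\,s_{t-i}.
\end{equation}
Choose a basis $y_{1},\ldots,y_{N}$ of $\fa$ and a linear form $\ell$ with $\ell(e)=1$. Substituting $y_{a}$ for $Y_{a}$ and multiplying gives a surjection $S_{n}\otimes Q_{i}\rightarrow G_{i,n}$. We denote its kernel by $Z_{i,n}$, so that
\begin{equation}\label{eq-betaZ}
\beta_{i,n}=\dim Q_{i}-\frac{\dim Z_{i,n}}{s_{n}}.
\end{equation}

\begin{lemma}\label{lem-decrease}
We have $\beta_{i,n}\geq\beta_{i,n+1}$ for all $i,n\geq 0$.
\end{lemma}
\begin{proof}
Since $Z_{i,n}^{+}\subset Z_{i,n+1}$, this follows from (\ref{eq-betaZ}) and Lemma \ref{lem-LYM}.
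\end{proof}

\subsection{General directions}
Fix an integer $r\geq 0$. We say that $e$ is \emph{$r$-general} if the functions
$$e'\mapsto\dim\fa_{e'}^{r-i}Q_{i},\quad 0\leq i\leq r,$$
are constant in a neighbourhood of $e$. These functions are bounded and integer-valued. They are lower semicontinuous, because $\fa_{e'}$ locally has a basis depending continuously on $e'$. Consequently, every non-empty open subset of $U\setminus\{0\}$ contains an $r$-general vector: take one at which their sum is maximal.

\begin{lemma}\label{lem-derive}
Assume that $e$ is $r$-general. If $i+n=r$ and $n\geq 1$, then
$$(\partial_{a}\otimes\ell)(Z_{i,n})\subset Z_{i+1,n-1}\quad\text{for }1\leq a\leq N.$$
\end{lemma}
\begin{proof}
Let $(e_{1},\ldots,e_{N},e)$ be the basis of $U$ dual to $(y_{1},\ldots,y_{N},\ell)$, and put $e(\varepsilon)=e-\varepsilon e_{a}$. Replacing $y_{a}$ by $y_{a}+\varepsilon\ell$ and keeping the other forms, we obtain a basis of $\fa_{e(\varepsilon)}$. Substituting this basis for the variables and multiplying, we get linear maps
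$$\mu_{\varepsilon}:S_{n}\otimes Q_{i}\rightarrow Q_{r}\quad\text{and}\quad\nu_{\varepsilon}:S_{n+1}\otimes Q_{i-1}\rightarrow Q_{r}.$$
The map $\Phi_{\varepsilon}(f,g)=\mu_{\varepsilon}(f)-\nu_{\varepsilon}(g)$ has image $\fa_{e(\varepsilon)}^{n}Q_{i}$. So its rank is constant near $\varepsilon=0$.

Let $f\in Z_{i,n}$. By the definition of $Z_{i,n}$, there is $g$ with $\Phi_{0}(f,g)=0$. Lemma \ref{lem-rank} then gives
$$\mu_{0}'(f)-\nu_{0}'(g)\in\fa^{n}Q_{i}.$$
By the chain rule, $\nu_{0}'(g)\in\fa^{n}\ell\,Q_{i-1}\subset\fa^{n}Q_{i}$. Hence $\mu_{0}'(f)\in\fa^{n}Q_{i}$. Again by the chain rule, $\mu_{0}'(f)$ is the image of $(\partial_{a}\otimes\ell)(f)\in S_{n-1}\otimes Q_{i+1}$ in $\fa^{n-1}Q_{i+1}$. Its class in $G_{i+1,n-1}=\fa^{n-1}Q_{i+1}/\fa^{n}Q_{i}$ is therefore zero.
\end{proof}

\begin{proposition}\label{prop-beta}
Let $Q$ be a Lefschetz quotient of weight $d$ on $\Omega$, let $1\leq r\leq d$, and let $e\in\Omega$ be $r$-general. Put $\beta_{i}:=\beta_{i,r-i}$ for $0\leq i\leq r$, and $\beta_{i}:=0$ for $r<i\leq d$. Then $\beta_{d-i}\leq\beta_{i}$ for $0\leq i\leq d/2$. Moreover,
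$$\dim Q_{r}=\sum_{i=0}^{r}\binom{r-i+N-1}{N-1}\beta_{i}\quad\text{and}\quad\sum_{t=0}^{r-1}\dim Q_{t}\geq\sum_{i=0}^{r}\binom{r-i+N-1}{N}\beta_{i}.$$
\end{proposition}
\begin{proof}
The formula for $\dim Q_{r}$ is (\ref{eq-hilb}). By (\ref{eq-hilb}) and Lemma \ref{lem-decrease},
$$\sum_{t=0}^{r-1}\dim Q_{t}=\sum_{i=0}^{r-1}\ \sum_{n=0}^{r-1-i}\beta_{i,n}s_{n}\geq\sum_{i=0}^{r-1}\beta_{i}\sum_{n=0}^{r-1-i}s_{n}=\sum_{i=0}^{r}\binom{r-i+N-1}{N}\beta_{i}.$$

It remains to compare $\beta_{i}$ with $\beta_{j}$, where $i\leq d/2$ and $j=d-i$. We may assume that $j\leq r$. Let $Z\subset S_{r-j}\otimes Q_{i}$ be the span of all partial derivatives of order $j-i$ of the elements of $Z_{i,r-i}$. Applying Lemma \ref{lem-LYM} $j-i$ times, we get
$$\frac{\dim Z}{s_{r-j}}\geq\frac{\dim Z_{i,r-i}}{s_{r-i}}.$$
Consider the composition
$$S_{r-j}\otimes Q_{i}\xrightarrow{\ 1\otimes\ell^{j-i}\ }S_{r-j}\otimes Q_{j}\longrightarrow G_{j,r-j}.$$
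It is surjective, because $Q_{j}=\ell^{j-i}Q_{i}+\fa Q_{j-1}$. It kills $Z$, as one sees by applying Lemma \ref{lem-derive} $j-i$ times. Therefore
$$\beta_{j}\leq\dim Q_{i}-\frac{\dim Z}{s_{r-j}}\leq\dim Q_{i}-\frac{\dim Z_{i,r-i}}{s_{r-i}}=\beta_{i},$$
where the last equality is (\ref{eq-betaZ}).
\end{proof}

\section{Shadows of families of faces}\label{sec-five}
We now combine the two previous sections to prove Theorems D and B.

\subsection{A substitute for the $h$-vector}

\begin{theorem}\label{theo-eta}
Let $P$ be a convex $d$-polytope, let $0\leq k\leq d-2$, and let $\cF$ be a non-empty set of $k$-faces of $P$. There exist real numbers $\eta_{0},\ldots,\eta_{d}\geq 0$, with $\eta_{d}>0$ and $\eta_{j}\leq\eta_{d-j}$ for $j\leq d/2$, such that
$$|\cF|=\sum_{j=0}^{d}\binom{j}{k}\eta_{j}\quad\text{and}\quad|\nabla\cF|\geq\sum_{j=0}^{d}\binom{j}{k+1}\eta_{j}.$$
\end{theorem}
\begin{proof}
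Put $\sigma=\sigma_{P}$ and $r=d-k$, so that $2\leq r\leq d$. By Subsection \ref{sec-fans}, we may regard $\cF$ as a set of $r$-dimensional faces of $\sigma$. Then $\nabla\cF$ becomes $\partial\cF$. Let $U$ and $Q$ be as in Subsection \ref{sec-eval}. We have $\dim U=N+1$ with $N=d+1-r=k+1$.

Let $\Omega$ be the intersection of $U$ with the interior of $\sigma$, which is non-empty by (G1). For $e\in\Omega$, restriction to $U$ maps $e^{\perp}$ onto $\fa_{e}$. Since $Q$ is a quotient of $L$, Corollary \ref{cor-HL} shows that $Q$ is a Lefschetz quotient of weight $d$ on $\Omega$.

Choose an $r$-general vector $e\in\Omega$ and set $\eta_{j}:=\beta_{d-j}$, with the numbers $\beta_{i}$ of Proposition \ref{prop-beta}. Note that $r-i+N-1=d-i$. So all the assertions, except for $\eta_{d}>0$, follow from Propositions \ref{prop-count} and \ref{prop-beta}.

Finally, $\eta_{d}=\dim(\fa_{e}^{r}Q_{0})/s_{r}$. Take $\tau\in\cF$. The interior point $e$ does not lie in $\lin{\tau}$, so there is $y\in\fa_{e}$ with $y(p_{\tau})\neq 0$. Multiplying the class of $1\in L_{0}$ by $y^{r}$, we get an element of $\fa_{e}^{r}Q_{0}$ whose coordinate indexed by $\tau$ is $y(p_{\tau})^{r}\,I_{\tau}(1)(p_{\tau})$. This number is nonzero by (G2). Thus $\eta_{d}>0$.
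\end{proof}

\subsection{The shadow inequality}
Note that $w_{k}>0$ if and only if $0\leq k\leq\lceil d/2\rceil$. For such $k$ we put
\begin{equation}\label{eq-mu}
\mu_{k}:=k+(k+1)\frac{w_{k+1}}{w_{k}}.
\end{equation}
In view of the identity $(k+1)\binom{j}{k+1}=(j-k)\binom{j}{k}$, the number $\mu_{k}$ is the mean of $\lceil d/2\rceil$ and $\lfloor d/2\rfloor$ with respective weights $\binom{\lceil d/2\rceil}{k}$ and $\binom{\lfloor d/2\rfloor}{k}$. In particular,
\begin{equation}\label{eq-mubounds}
d/2\leq\mu_{k}\leq\lceil d/2\rceil.
\end{equation}

\begin{theorem}\label{theo-shadow}
Let $P$ be a convex polytope of dimension $d\geq 2$, let $0\leq k<\lceil d/2\rceil$, and let $\cF$ be a non-empty set of $k$-faces of $P$. Then
$$|\nabla\cF|\geq\frac{w_{k+1}}{w_{k}}\,|\cF|,$$
and the inequality is strict if $k\geq 1$.
\end{theorem}
\begin{proof}
We have $k\leq d-2$, so Theorem \ref{theo-eta} applies. Set $\psi(j):=\binom{j}{k}(j-\mu_{k})$. By (\ref{eq-mu}),
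\begin{equation}\label{eq-psi}
(k+1)\left(|\nabla\cF|-\frac{w_{k+1}}{w_{k}}|\cF|\right)\geq\sum_{j=0}^{d}\eta_{j}\,\psi(j).
\end{equation}
Let $\lceil d/2\rceil\leq j\leq d$. By (\ref{eq-mubounds}) we have $\psi(j)\geq 0$. We claim that also $\psi(j)+\psi(d-j)\geq 0$. Indeed, the mean of $j$ and $d-j$ with weights $\binom{j}{k}$ and $\binom{d-j}{k}$ is
$$\frac{d}{2}+\left(j-\frac{d}{2}\right)\frac{1-\theta_{j}}{1+\theta_{j}},\quad\text{where }\theta_{j}=\binom{d-j}{k}\Big/\binom{j}{k}\in[0,1].$$
Since $\theta_{j}$ is non-increasing in $j$, this mean is non-decreasing in $j$. It equals $\mu_{k}$ for $j=\lceil d/2\rceil$. So it is always at least $\mu_{k}$, which is the claim.

For $j>d/2$ we deduce that
$$\eta_{j}\psi(j)+\eta_{d-j}\psi(d-j)=(\eta_{j}-\eta_{d-j})\,\psi(j)+\eta_{d-j}\big(\psi(j)+\psi(d-j)\big)\geq 0.$$
If $d$ is even, the remaining term $\eta_{d/2}\psi(d/2)$ is zero. Hence the right-hand side of (\ref{eq-psi}) is nonnegative. If $k\geq 1$, then $\psi(0)=0$, while $\psi(d)>0$ because $d>\lceil d/2\rceil$. As $\eta_{d}>0$, the indices $d$ and $0$ together contribute a positive amount, and the inequality is strict.
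\end{proof}

\begin{remark}
For even $d$, Theorem \ref{theo-shadow} reads $(k+1)|\nabla\cF|\geq(d/2-k)|\cF|$. By (\ref{eq-mubounds}), this inequality also holds for odd $d$.
\end{remark}

\section{Consequences for face numbers}\label{sec-six}
In this last section we prove Theorems A and C, and we check that the constants of Theorem B cannot be improved.

\subsection{Ratios of face numbers}

\begin{example}\label{ex-cyclic}
Let $d\geq 2$ and let $D_{n}$ be the polar of the cyclic polytope $C(n,d)$. It is simple, and its face numbers are
$$f_{k}(D_{n})=\sum_{j=0}^{d}\binom{j}{k}h_{j},\quad\text{where }h_{j}=h_{d-j}=\binom{n-d-1+j}{j}\text{ for }j\leq d/2,$$
see \cite[Chapter 8]{Zie95}. As $n\rightarrow\infty$, the entries $h_{\lfloor d/2\rfloor}=h_{\lceil d/2\rceil}$ dominate the others. So $f_{k}(D_{n})/f_{0}(D_{n})$ tends to $w_{k}$ for every $k$. Moreover, $f_{k}(D_{n})$ is a polynomial in $n$ of degree $\min(d-k,\lfloor d/2\rfloor)$.
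\end{example}

\begin{corollary}\label{cor-ratio}
Let $0\leq j<k\leq d-1$. As $P$ runs over the convex $d$-polytopes,
$$\inf_{P}\frac{f_{k}(P)}{f_{j}(P)}=\inf_{P}\frac{f_{d-1-k}(P)}{f_{d-1-j}(P)}=\begin{cases}w_{k}/w_{j}&\text{if }k\leq\lceil d/2\rceil,\\ 0&\text{otherwise.}\end{cases}$$
\end{corollary}
\begin{proof}
The two infima agree by polarity. Theorem \ref{theo-shadow}, applied to the set of all faces of each dimension from $j$ to $k-1$, gives the lower bound in the first case. Example \ref{ex-cyclic} gives the upper bound in both cases.
\end{proof}

\begin{example}
The table lists the inequalities of Theorem \ref{theo-shadow} with $k\geq 1$ in small dimensions.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$d$ & $(w_{0},\ldots,w_{\lceil d/2\rceil})$ & Inequalities\\
\hline\hline
$4$ & $(1,2,1)$ & $2f_{2}>f_{1}$\\
\hline
$5$ & $(1,\frac{5}{2},2,\frac{1}{2})$ & $5f_{2}>4f_{1}$,\quad $4f_{3}>f_{2}$\\
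\hline
$6$ & $(1,3,3,1)$ & $f_{2}>f_{1}$,\quad $3f_{3}>f_{2}$\\
\hline
$7$ & $(1,\frac{7}{2},\frac{9}{2},\frac{5}{2},\frac{1}{2})$ & $7f_{2}>9f_{1}$,\quad $9f_{3}>5f_{2}$,\quad $5f_{4}>f_{3}$\\
\hline
\end{tabular}
\end{center}
\end{example}

\subsection{Partial unimodality}
In this subsection $d\geq 3$. We put $q:=\lceil(d-1)/4\rceil$, so that $d-1-q=\lfloor 3(d-1)/4\rfloor$.

\begin{theorem}\label{theo-bjorner}
Let $P$ be a convex polytope of dimension $d\geq 3$. If $0\leq k<q$, then $|\nabla\cF|>|\cF|$ for every non-empty set $\cF$ of $k$-faces of $P$. In particular,
$$f_{0}<f_{1}<\cdots<f_{q}\quad\text{and}\quad f_{d-1-q}>\cdots>f_{d-2}>f_{d-1}.$$
On the other hand, there are $d$-polytopes with $f_{q}>f_{q+1}$, and $d$-polytopes with $f_{d-2-q}<f_{d-1-q}$.
\end{theorem}
\begin{proof}
By (\ref{eq-mu}), the difference $w_{k+1}-w_{k}$ has the same sign as $\mu_{k}-(2k+1)$. If $k<q$, then $4k+2\leq d$, and (\ref{eq-mubounds}) gives $w_{k+1}\geq w_{k}$. For $k\geq 1$ we conclude by the strict inequality of Theorem \ref{theo-shadow}. For $k=0$ we use $w_{1}/w_{0}=d/2>1$. This proves the first claim and the first chain. The second chain is the first one for the polar polytope.

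For $k=q$ we have $d\leq 4q+1$, so $\mu_{q}\leq\lceil d/2\rceil\leq 2q+1$. The second inequality is strict unless $d=4q+1$. In that case the weight $\binom{\lfloor d/2\rfloor}{q}$ is positive, and the first inequality is strict. Thus $w_{q+1}<w_{q}$. By Example \ref{ex-cyclic}, the polytopes $D_{n}$ and $C(n,d)$ give the required examples for large $n$.
\end{proof}

Since Theorem \ref{theo-bjorner} applies to all families of faces, it has consequences for the face lattice itself.

\begin{corollary}
Let $P$ be a convex polytope of dimension $d\geq 3$.
\begin{itemize}
\item[(i)] For $0\leq k<q$, there is an injection from the $k$-faces to the $(k+1)$-faces of $P$ that sends each face to a face containing it.
\item[(ii)] Every antichain of maximum size in the face lattice of $P$ consists of faces whose dimensions lie between $q$ and $d-1-q$.
\end{itemize}
\end{corollary}
\begin{proof}
Assertion (i) follows from Theorem \ref{theo-bjorner} and Hall's marriage theorem. For (ii), consider an antichain of maximum size. It does not contain the empty face. Let $k$ be the least dimension of its members, and let $\cF$ be the set of its $k$-dimensional members. Then $\nabla\cF$ is disjoint from the antichain, and replacing $\cF$ by $\nabla\cF$ gives another antichain. If $k<q$, the new antichain is larger, which is impossible. The upper bound on the dimensions follows by polarity.
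\end{proof}

\subsection{Comparison with cyclic polytopes}
We first restate Theorem \ref{theo-shadow} for subcomplexes.

\begin{corollary}\label{cor-subcomplex}
Let $K$ be a subcomplex of the boundary complex of a convex polytope of dimension $d\geq 2$. Then the sequence
$$a_{i}(K):=\frac{f_{i}(K)}{w_{d-1-i}},\quad\lfloor d/2\rfloor-1\leq i\leq d-1,$$
is non-increasing.
\end{corollary}
\begin{proof}
Let $\lfloor d/2\rfloor\leq i\leq d-1$. We may assume that $f_{i}(K)>0$. The $i$-faces of $K$ correspond to a family $\cF$ of $k$-faces of the polar polytope, where $k=d-1-i<\lceil d/2\rceil$. The members of $\nabla\cF$ correspond to $(i-1)$-faces of $K$. So $a_{i-1}(K)\geq a_{i}(K)$ by Theorem \ref{theo-shadow}.
\end{proof}

One special case is an inequality of Gr\"unbaum--Kalai--Sarkaria type in which the cells need not be simplices. For simplicial complexes see \cite{Kal91, Adi18}.

\begin{corollary}
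Let $k\geq 1$ and let $K$ be a subcomplex of a regular polyhedral subdivision of a polytope in $\R^{2k}$. Then $f_{k}(K)\leq(k+2)f_{k-1}(K)$.
\end{corollary}
\begin{proof}
Lifting the subdivision, and taking pyramids if necessary, we realize $K$ as a subcomplex of the boundary complex of a polytope of dimension $d=2k+1$. In this dimension $w_{k}=(k+2)/2$ and $w_{k+1}=1/2$. So the claim is the inequality $a_{k}(K)\leq a_{k-1}(K)$.
\end{proof}

Below the middle dimension we use the following case of Wegner's theorem.

\begin{theorem}\cite{Weg84}\label{theo-wegner}
Let $K$ be a finite polytopal complex and let $0\leq j\leq i<n$ be integers. If $f_{i}(K)\geq\binom{n}{i+1}$, then $f_{j}(K)\geq\binom{n}{j+1}$.
\end{theorem}

\begin{theorem}\label{theo-kalai}
Let $K$ be a subcomplex of the boundary complex of a convex polytope of dimension $d\geq 2$. Let $0\leq j\leq i\leq d-1$ and $n>d$. If $f_{i}(K)\geq f_{i}(C(n+\lceil d/2\rceil,d))$, then $f_{j}(K)\geq f_{j}(C(n,d))$.
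\end{theorem}
\begin{proof}
Put $m=\lfloor d/2\rfloor$. Let $C$ and $C'$ be the boundary complexes of $C(n,d)$ and $C(n+\lceil d/2\rceil,d)$. In a cyclic polytope any $m$ vertices span a face. So for $i\leq m-1$ the result follows from Theorem \ref{theo-wegner}.

Assume that $i\geq m$. Let $\kappa=1$ if $d$ is even and $\kappa=2$ if $d$ is odd. Then $w_{d-m}=1/\kappa$, so $a_{m-1}(C)=\kappa\binom{n}{m}$. The number of facets of $C'$ is $\binom{n}{m}+\binom{n-1}{m-1}$ for even $d$, and $2\binom{n}{m}$ for odd $d$, see \cite[Chapter 8]{Zie95}. Hence $a_{d-1}(C')\geq a_{m-1}(C)$. For $m-1\leq j\leq i$, Corollary \ref{cor-subcomplex} applied to $K$, $C'$ and $C$ gives
$$a_{j}(K)\geq a_{i}(K)\geq a_{i}(C')\geq a_{d-1}(C')\geq a_{m-1}(C)\geq a_{j}(C).$$
This proves the theorem for $j\geq m-1$. In particular $f_{m-1}(K)\geq\binom{n}{m}$, and the remaining values of $j$ follow from Theorem \ref{theo-wegner}.
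\end{proof}

\end{document}
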